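\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[lem]{Example}
\newtheorem{rem}[lem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pb}{\mathcal{P}}
\newcommand{\qpb}{\overline{\mathcal{P}}}
\newcommand{\bl}{\mathcal{B}}
\newcommand{\wn}{\mathcal{W}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\wt}{\widetilde}

\title{The third homology of the Milnor ring of a field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a field which contains a primitive $\ell$-th root of unity or has
characteristic $\ell$, where $\ell$ is any prime. We use the Bloch--Wigner
sequence to show that the third homology of the algebra $K^M_\bullet(F)/\ell$
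is concentrated in degree three. This proves the Koszulity conjecture for
Galois cohomology in the first homological degree beyond the norm residue
theorem.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview and background}
The subject of this article is the relations that hold among the Steinberg
relations of a field $F$. In degree two they are described by the exact
sequence
\[
0\to \bl(F)\to \pb(F)\to \mathrm{S}^2_{\Z}(F^\times)\to K_2(F)\to 0,
\]
where $\pb(F)$ is the scissors congruence group and $\bl(F)$ is the Bloch
group. The Bloch--Wigner theorem relates $\bl(F)$ to the third homology of
$\mathrm{SL}_2(F)$ and to indecomposable $K_3$; see Dupont--Sah \cite{DS},
Suslin \cite{SusB} and, for its refined form over local rings, Hutchinson
\cite{Hut}.

For the whole Milnor ring $A$, with coefficients in a field $k$, the relations
among the relations are measured by the third of the graded groups
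\[
H_q(A):=\Tor^A_q(k,k).
\]
This group is again tied to the homology of linear groups. Galatius, Kupers
and Randal-Williams \cite{GKRW} have shown that, rationally and for $n\geq 5$,
its part of degree $n$ maps onto the indecomposables of
$H_{n+1}(\mathrm{GL}_n(F),\mathrm{GL}_{n-1}(F))$ over the Milnor ring.

Fix a prime $\ell$ and put $k=\mathbb{F}_\ell$ and $A(F)=K^M_\bullet(F)/\ell$.
Call $F$ \emph{admissible} if it contains a primitive $\ell$-th root of unity
or has characteristic $\ell$. For $\ell=2$ every field is admissible. In the
first case $A(F)$ is the Galois cohomology algebra $H^\bullet(F,k)$, by the
norm residue theorem of Rost and Voevodsky \cite{Voe}.

The \emph{Koszulity conjecture} of Positselski and Vishik (\cite{PV}; see
\cite{PosAT} for characteristic $\ell$) asserts that, for admissible $F$, the
group $H_q(A(F))$ is concentrated in degree $q$ for every $q$. It is equivalent
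to the statement that motivic cohomology with coefficients in $k$ is computed
by extensions of mixed Tate motives \cite{PosAT}. For $q\leq 2$ it says that
the algebra is quadratic, which for Galois cohomology is the content of the
norm residue theorem. The conjecture has been proved for special classes of
fields, among them local and global fields \cite{PosNF} and fields whose
maximal pro-$\ell$ Galois group is of elementary type \cite{MPQT}. For general
fields we know of no published result with $q>2$, even in degree $4$, the
first degree in which there is anything to prove.

Our main result (Theorem \ref{thm:main}) settles the case $q=3$:
\emph{for every admissible field $F$,}
\[
H_3(A(F))_n=0\qquad\text{for all }n\neq 3 .
\]
Equivalently, writing $A=A(F)$, for every $n\geq 1$ the Koszul complex
\begin{equation}\label{eq:kos}
A_{n-3}\ot C\to A_{n-2}\ot R\to A_{n-1}\ot A_1\to A_n\to 0
\end{equation}
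is exact. Here $R\subset A_1^{\ot 2}$ is the space of Steinberg relations and
$C=(R\ot A_1)\cap(A_1\ot R)$.

We also describe the two spaces $R$ and $C$. Modulo the relations
$\{x\}\ot\{-x\}$, the space $R$ is a reduced scissors congruence group mod
$\ell$ (Theorem \ref{thm:bw}). Every element of $C$ is \emph{additive}
(Theorem \ref{thm:add}): like the symbol of a trilogarithm, it is accounted for
by identities $x+y=z$ in $F$, with no use of the multiplication.

The proof has two parts. Semilocal simplices are used to show that every class
over $F$ is the difference of two specializations of a class over $F(t)$. This
device comes from the work of Suslin and Voevodsky \cite{SV}. We then adjoin
the irreducible polynomials $P$ one at a time, in the manner of Milnor
\cite{Mil} and Bass--Tate \cite{BT}, and show that no new class of degree
$n\geq4$ appears. For this one must lift $C$ from the field $F[t]/(P)$ using
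only polynomials of degree less than $\deg P$. Such a lifting of $F[t]/(P)$
respects addition but not multiplication, which is why we need Theorem
\ref{thm:add}.

\begin{rem}
The closest earlier calculation is that of Rudenko \cite{Rud}, who used the
filtration by degree to study Goncharov's weight three complex of $F(t)$ with
rational coefficients. Section \ref{sec:filt} is a counterpart of it with
finite coefficients, valid also at the primes $2$ and $3$. For the rational
theory in weight three see also Bolbachan \cite{Bol} and
Kupers--Rudenko--Sierra \cite{KRS}.
\end{rem}

\begin{rem}
We do not prove the full Koszulity conjecture. To treat $q=4$ by this method
one would need, in particular, the analogue of Theorem \ref{thm:add} in degree
four.
\end{rem}

\subsection{Layout of article}
Section \ref{sec:rev} collects the facts that we need about graded algebras,
Milnor rings and Bloch groups. In section \ref{sec:simp} we carry out the
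reduction to $F(t)$ and determine $R$. Additive tensors are defined in section
\ref{sec:add}. Section \ref{sec:filt} contains the main calculation, and ends
with the proof of Theorem \ref{thm:add}. In section \ref{sec:main} we prove the
main theorem and give an application to Galois groups.

\subsection{Some notation}
Unadorned tensor products are over $k$. Let $\OO$ be a field, or a semilocal
ring with infinite residue fields. Let $\wn(\OO)$ be the set of $x$ such that
$x$ and $1-x$ are units. We write $V(\OO)=\OO^\times/\ell$ additively, with
$\{x\}$ the class of $x$, and put $\eps=\{-1\}$, so that $2\eps=0$. For
$x\in\wn(\OO)$ let
\[
\lambda(x)=\{x\}\ot\{1-x\},
\]
and let $R(\OO)$ be the span of these tensors. Then $A(\OO)$ is the quadratic
algebra with generators $V(\OO)$ and relations $R(\OO)$.

For vectors $a,b$ and a $2$-tensor $w=\sum b_i\ot c_i$ we put
\begin{gather*}
q(a)=(a+\eps)\ot a,\qquad a*b=a\ot b+b\ot a,\\
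a\bullet w=\sum\,(a\ot b_i\ot c_i+b_i\ot a\ot c_i+b_i\ot c_i\ot a).
\end{gather*}
Note that
\begin{equation}\label{eq:pol}
q(a+b)=q(a)+q(b)+a*b,\qquad a*a=2q(a).
\end{equation}
The span of the $q(a)$, $a\in V(\OO)$, is denoted $S(\OO)$. It is contained in
$R(\OO)$, since $\{x,-x\}=0$. In particular $A(\OO)$ is graded-commutative.

\section{Milnor rings and Bloch groups}\label{sec:rev}

\subsection{The homology of a graded algebra}
Let $A=k\oplus A_1\oplus A_2\oplus\cdots$ be a graded algebra. The groups
$H_q(A)$ are the homology of the reduced bar complex, whose $q$-th term is
$A_{>0}^{\ot q}$ (see \cite[Chapter 1]{PP}). Thus $H_q(A)_n=0$ for $n<q$. If
$R_A$ is the kernel of $A_1\ot A_1\to A_2$, then
\[
H_2(A)_2=R_A,\qquad H_3(A)_3=C(A):=(R_A\ot A_1)\cap(A_1\ot R_A).
\]
The algebra is quadratic exactly when $H_1(A)$ and $H_2(A)$ are concentrated in
degrees $1$ and $2$ respectively. We abbreviate $C(A(F))$ to $C(F)$.

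\subsection{Residues and specializations}
Let $P\in F[t]$ be monic and irreducible, with residue field $E$. By
\cite[\S2]{Mil} there is an algebra homomorphism $s_P:A(F(t))\to A(E)$ which
sends $\{P^iu\}$ to $\{\bar u\}$ when $u$ is a unit at $P$. There is also a
linear map $\partial_P:A(F(t))\to A(E)$ of degree $-1$ such that
\[
\partial_P(a)=0,\qquad \partial_P(\{P\}a)=s_P(a)
\]
whenever $a$ is a product of classes of units at $P$. For $c\in F$ we write
$s_c$ for $s_{t-c}$. It is a left inverse of $A(F)\to A(F(t))$.

\subsection{Scissors congruence groups and Bloch groups}
Let $F$ be an infinite field. The abelian group $\pb(F)$ has generators $[x]$,
$x\in\wn(F)$, and relations
\begin{equation}\label{eq:five}
[x]-[y]+\left[\frac yx\right]-\left[\frac{1-x^{-1}}{1-y^{-1}}\right]
+\left[\frac{1-x}{1-y}\right]=0\qquad(x\neq y).
\end{equation}
Let $\mathrm{S}^2_\Z(F^\times)$ be the quotient of $F^\times\ot_\Z F^\times$ by
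the elements $x\ot y+y\ot x$, and write $x\circ y$ for the class of $x\ot y$.
The homomorphism $\delta:[x]\mapsto x\circ(1-x)$ has cokernel $K_2(F)$, and its
kernel is the Bloch group $\bl(F)$. We have
$\delta([x]+[x^{-1}])=x\circ(-x)$.

\begin{thm}[Suslin]\label{thm:sus}
Let $F$ be an infinite field.
\begin{enumerate}
\item The map $\bl(F)\to\bl(F(t))$ is an isomorphism.
\item If $\zeta\in F$ is a primitive $\ell$-th root of unity, every element of
$K_2(F)$ killed by $\ell$ has the form $\{\zeta,a\}$. If $F$ has characteristic
$\ell$, then $K_2(F)$ has no $\ell$-torsion.
\end{enumerate}
\end{thm}

Part (1) is deduced from the Bloch--Wigner sequence in \cite[\S5]{SusB}. Part
(2) is proved in \cite[\S1]{SusT}.

We let $\qpb(F)$ be the quotient of $\pb(F)/\ell$ by the elements
$[x]+[x^{-1}]$ and $[x]+[1-x]$. Then $\lambda$ induces a surjection
\[
\bar\lambda:\qpb(F)\to R(F)/S(F).
\]
Put $[0]=[1]=[\infty]=0$ in $\qpb(F)$. The cross ratio then defines an
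alternating $\qpb(F)$-valued function of four points of $\mathbb{P}^1(F)$, which
we take to be zero when two points coincide. It satisfies the five-term identity
for all quintuples, distinct or not. Hence for $c\in F$ there is a
specialization homomorphism
\[
s_c:\qpb(F(t))\to\qpb(F),\qquad [f]\mapsto[f(c)].
\]

\begin{lem}\label{lem:const}
If $F$ is infinite and admissible, then $s_0$ and $s_1$ agree on the kernel of
$\bar\lambda$ in $\qpb(F(t))$.
\end{lem}

\begin{proof}
Represent an element of the kernel by $z\in\pb(F(t))$. After altering $z$ by
elements $[x]+[x^{-1}]$ we have $\delta z=\ell y$ for some $y$. The image of $y$
in $K_2(F(t))$ is killed by $\ell$. By Theorem \ref{thm:sus} (2), applied to
$F(t)$, we can write $y=y_0+\delta z'$ with $\ell y_0=0$. Then $z-\ell z'$ lies
in $\bl(F(t))$, and so comes from $F$ by Theorem \ref{thm:sus} (1).
\end{proof}

\section{Reduction to the rational function field}\label{sec:simp}

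In this section $F$ is an infinite admissible field.

\subsection{Semilocal simplices}
Let $\OO_p$ be the semilocal ring of the simplex
$\operatorname{Spec}F[t_0,\ldots,t_p]/(\sum t_i-1)$ at its $p+1$ vertices. These
rings form a simplicial ring $\OO_\bullet$. We have $\OO_0=F$ and
$\OO_1\subset F(t)$, and the two face maps $\OO_1\to F$ are evaluation at $0$
and at $1$. We use the following results on motivic cohomology.

\begin{thm}\label{thm:mot}
Let $\OO=\OO_p$.
\begin{enumerate}
\item $H^i(\OO,\Z/\ell(n))=0$ for $i>n$, and
$H^n(\OO,\Z/\ell(n))\cong A_n(\OO)$ naturally \cite{Kerz}.
\item If $\operatorname{char}F\neq\ell$, then
$H^i(\OO,\Z/\ell(n))\cong H^i_{\text{\'et}}(\OO,\mu_\ell^{\ot n})$ for $i\leq n$
\cite{SV,Voe}. If $\operatorname{char}F=\ell$, then $H^i(\OO,\Z/\ell(n))=0$ for
$i<n$ \cite{GL}.
\item For $n\geq1$ the total complex of the simplicial complex
$p\mapsto R\Gamma(\OO_p,\Z(n))$ is acyclic \cite[\S2]{SusG}.
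\end{enumerate}
\end{thm}

Part (3) rests on the rational contractibility argument of \cite[\S9]{SV}. In
the language of \cite{Levine}, it is the vanishing of the zeroth slice of
$\Z(n)$.

\begin{lem}\label{lem:acyc}
For $n\geq 2$ the simplicial vector space $A_n(\OO_\bullet)$ is acyclic. The
homotopy of $V(\OO_\bullet)=A_1(\OO_\bullet)$ vanishes outside dimension $2$.
\end{lem}

\begin{proof}
In characteristic $\ell$ the only cohomology group of
$R\Gamma(\OO_p,\Z/\ell(n))$ is $A_n(\OO_p)$. So $A_n(\OO_\bullet)$ is acyclic
for all $n\geq1$, by Theorem \ref{thm:mot} (3).

Otherwise, multiplication by a primitive root
$\zeta\in H^0(F,\Z/\ell(1))$ gives a morphism $\Z/\ell(n-1)\to\Z/\ell(n)$. By
parts (1) and (2), the only cohomology group of its cone on $\OO_p$ is
$A_n(\OO_p)$, in degree $n$. For $n\geq2$ both terms have acyclic total complex.
For $n=1$ the total complex of the source is $k$ and that of the target is
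acyclic, so $A_1(\OO_\bullet)[-1]\simeq k[1]$.
\end{proof}

\begin{prop}\label{prop:diff}
For every $n\geq3$ the map
\[
s_1-s_0:H_3(A(F(t)))_n\to H_3(A(F))_n
\]
is surjective.
\end{prop}

\begin{proof}
Consider the double complex whose $(p,q)$ term is the part of degree $n$ of
$A_{>0}(\OO_p)^{\ot q}$. By Lemma \ref{lem:acyc} and the Eilenberg--Zilber
theorem, its homology in the simplicial direction vanishes unless $q=n$ and
$p=2n$. Hence the third homology of the total complex is zero.

The other spectral sequence has $E^2_{p,q}=\pi_pH_q(A(\OO_\bullet))_n$. The
algebras $A(\OO_p)$ are quadratic and $n\geq3$, so these terms vanish for
$q\leq2$. Therefore $E^2_{0,3}=0$. This says that the difference of the two face
maps $H_3(A(\OO_1))_n\to H_3(A(F))_n$ is surjective. The face maps factor
through $s_0$ and $s_1$.
\end{proof}

\subsection{The Bloch--Wigner sequence modulo $\ell$}

\begin{thm}\label{thm:bw}
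The map $\bar\lambda:\qpb(F)\to R(F)/S(F)$ is an isomorphism.
\end{thm}

\begin{proof}
Lemma \ref{lem:acyc} and the exact sequence $0\to R\to V\ot V\to A_2\to0$ give
$\pi_1R(\OO_\bullet)=0$. For $x\in F^\times$ the unit $1+(x-1)t$ of $\OO_1$ joins
$q(\{x\})$ to $q(0)=0$, so $\pi_0S(\OO_\bullet)=0$. It follows that
$\pi_1(R/S)(\OO_\bullet)=0$.

Let $N_\bullet$ be the kernel of the surjection
$k[\wn(\OO_\bullet)]\to(R/S)(\OO_\bullet)$ induced by $\lambda$. Then
$\pi_0N_\bullet$ embeds in $\pi_0k[\wn(\OO_\bullet)]$. The latter is identified
with $k$ by the sum of the coefficients, since $x+(y-x)t\in\wn(\OO_1)$ joins any
two elements $x,y$ of $\wn(F)$.

Let $z\in N_0$. The coefficients of (\ref{eq:five}) have sum $1$. So, without
changing the class of $z$ in $\qpb(F)$, we may assume that its coefficients have
sum $0$. Then $z=y(1)-y(0)$ for some $y\in N_1$. The class of $y$ in
$\qpb(F(t))$ is killed by $\bar\lambda$. By Lemma \ref{lem:const}, $z=0$ in
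$\qpb(F)$.
\end{proof}

\section{Additive tensors and special elements in $C(F)$}\label{sec:add}

\subsection{The space $M(F)$}
Let $F$ be any field. Let $V^+(F)$ be the $k$-vector space with generators
$\eps$ and $(x)$, $x\in F\setminus\{0\}$, and relations $(-x)=(x)+\eps$. Again
$2\eps=0$. Let $R^+(F)\subset V^+(F)^{\ot2}$ be spanned by the $q(a)$,
$a\in V^+(F)$, together with the tensors
\begin{equation}\label{eq:arn}
\big((x)-(z)\big)\ot\big((y)-(z)\big),\qquad x+y=z,\quad x,y,z\neq0.
\end{equation}
It contains all $a*b$ and all $a\ot(a+\eps)$. Put
\[
C^+(F)=\big(R^+(F)\ot V^+(F)\big)\cap\big(V^+(F)\ot R^+(F)\big).
\]
These spaces depend only on the additive group of $F$. \emph{They are functorial
for injective additive maps.}

The map $V^+(F)\to V(F)$, $(x)\mapsto\{x\}$, carries $R^+(F)$ onto $R(F)$. We let
$M(F)\subset C(F)$ be the image of $C^+(F)$, and call its elements
\emph{additive}.

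\begin{lem}\label{lem:spec}
For $c\in F$ we have $s_c(M(F(t)))\subset M(F)$.
\end{lem}

\begin{proof}
Let $f_0$ denote the leading coefficient of the expansion of $f$ at $t=c$. The
map $(f)\mapsto(f_0)$ lifts $s_c$ to $V^+$, and it is enough to see that it
preserves $R^+$. Consider (\ref{eq:arn}). If $x,y,z$ have the same order at $c$,
then $x_0+y_0=z_0$. If $x$ or $y$ has greater order than the other two, one
factor maps to zero. If $z$ has greater order than the other two, then
$y_0=-x_0$ and the image has the form $a\ot(a+\eps)$.
\end{proof}

\subsection{Some additive tensors}

\begin{lem}\label{lem:words}
The following tensors lie in $M(F)$:
\begin{enumerate}
\item $a\bullet w$ and $a\ot(a+\eps)\ot a$, for $a\in V(F)$ and $w\in R(F)$;
\item for $u\in\wn(F)$, the tensors
\[
\{u\}\ot q(\{1-u\})',\qquad q(\{1-u\})\ot\{u\},\qquad q(\{u\})\ot\{1-u\},
\]
where $q(a)'=a\ot(a+\eps)$;
\item for distinct $x,y\in\wn(F)$, with $u=x/y$ and $v=(1-x)/(1-y)$, the tensor
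\begin{multline*}
c(x,y)=\lambda(u)\ot\{1-y\}-\lambda(v)\ot\{y\}\\
+\big(\{u\}\ot\{1-x\}-\{v\}\ot\{y\}\big)\ot\{1-v\}.
\end{multline*}
\end{enumerate}
\end{lem}

\begin{proof}
For (1) and (2), lift $a$ to $V^+$, lift $w$ to $R^+$, and lift $\{u\}$ and
$\{1-u\}$ to $(u)-(1)$ and $(1-u)-(1)$. The same formulas then visibly define
elements of $C^+$.

For (3) put
\begin{gather*}
a=(x)-(1),\quad b=(1-x)-(1),\quad a'=(y)-(1),\quad b'=(1-y)-(1),\\
\mathbf u=a-a',\quad \mathbf u^*=(y-x)-(y),\quad
\mathbf v=b-b',\quad \mathbf v^*=(x-y)-(1-y).
\end{gather*}
The tensors $a\ot b$, $a'\ot b'$, $\mathbf u\ot\mathbf u^*$ and
$\mathbf v\ot\mathbf v^*$ are of the form (\ref{eq:arn}). The tensor $c(x,y)$ is
the image of
\begin{multline*}
(\mathbf u\ot\mathbf u^*)\ot b'-(\mathbf v\ot\mathbf v^*)\ot a'
+(\mathbf u\ot b-\mathbf v\ot a')\ot\mathbf v^*\\
=\mathbf u\ot(\mathbf u^*\ot b'+b\ot\mathbf v^*)-\mathbf v\ot(\mathbf v^**a').
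\end{multline*}
The left side lies in $R^+\ot V^+$, because
\begin{equation}\label{eq:w0}
\mathbf u\ot b-\mathbf v\ot a'=a\ot b-a'\ot b'-a'*(b-b').
\end{equation}
The right side lies in $V^+\ot R^+$, because modulo $R^+$ we have
\[
\mathbf u^*\ot b'+b\ot\mathbf v^*\equiv b'\ot(\mathbf v^*-\mathbf u^*)
=b'\ot a'-b'\ot(b'+\eps)\equiv0.\qedhere
\]
\end{proof}

\begin{rem}
The tensor $c(x,y)$ is the symbol, in the sense of Goncharov \cite{Gon}, of the
iterated integral from $y$ to $x$ of the three forms $dz/z$, $dz/(z-1)$ and
$dz/(z-y)$.
\end{rem}

\section{The filtration of $A(F(t))$}\label{sec:filt}

In this section $F$ is again infinite and admissible. Choose a well-ordering of
the monic irreducible polynomials in $F[t]$ along which the degree does not
decrease. Until subsection \ref{sub:add} we fix one such polynomial $P$, of degree
$d$, and put $E=F[t]/(P)$ and $\pi=\{P\}$.

Let $U\subset F(t)^\times$ be generated by $F^\times$ and the irreducibles $Q<P$.
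It contains every nonzero polynomial of degree less than $d$. Let
$A\subset A(F(t))$ be the subalgebra generated by the $\{u\}$, $u\in U$, and let
$A'$ be generated by $A$ and $\pi$. We write
\[
V=A_1,\quad R=R_A,\qquad V'=A'_1=V\oplus k\pi,\quad R'=R_{A'},
\]
and we let $S$ be the span of the $q(a)$, $a\in V$. Let $\rho:A\to A(E)$ be the
restriction of $s_P$, and let $T=\ker(\rho|_V)$.

\subsection{Special units}
For $x\in E$, let $\wt x$ be the polynomial of degree less than $d$ which
represents $x$. The map $x\mapsto\wt x$ is additive and injective. For $x\in U$ we
write $\wt x$ for the polynomial so attached to the residue of $x$.

Call $u\in U$ \emph{special} if $u=1$ or $(1-u)/P\in U$. In that case $\{u\}\in T$,
and $\{1-u\}\in\pi+V$ if $u\neq1$. Call $x,y\in U$ \emph{adjacent} if $x/y$ is
special; this relation is symmetric. We always verify adjacency by the following
evident criterion, in which $f,g,f',g'\in U$ are polynomials:
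\begin{equation}\label{eq:deg}
\parbox{0.8\textwidth}{if $f/g$ and $f'/g'$ have the same residue in $E$ and
$\deg(fg'-f'g)<2d$, then they are adjacent.}
\end{equation}
In particular $u_N:=N/\wt N$ is special for every polynomial $N\in U$ of degree
less than $2d$.

\begin{lem}\label{lem:small}
\begin{enumerate}
\item Every $x\in E^\times$ is the residue of $f/g$ for some nonzero polynomials
$f,g$ of degree at most $d/2$.
\item Any two elements $x,y\in E^\times$ are the residues of $f/g$ and $h/g$ for
some nonzero polynomials $f,g,h$ of degree at most $2d/3$.
\end{enumerate}
\end{lem}

\begin{proof}
In (2), the conditions $\bar f=x\bar g$ and $\bar h=y\bar g$ are $2d$ linear
equations in $3(\lfloor2d/3\rfloor+1)>2d$ unknowns. In a nonzero solution all three
polynomials are nonzero, since their degrees are less than $d$. The proof of (1)
is the same.
\end{proof}

The next lemma is Milnor's argument \cite[\S2]{Mil}, applied to one polynomial at
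a time.

\begin{lem}\label{lem:mil}
\begin{enumerate}
\item $T$ is spanned by the $\{u_N\}$ for which $\deg N=d$ or
$N=\wt x\,\wt y$ with $x,y\in E^\times$.
\item $\rho$ is surjective, and $\partial_P$ induces an isomorphism of right
$A$-modules $A'/A\to A(E)$ of degree $-1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $T_0\subset T$ be the span in (1). The map $x\mapsto\{\wt x\}$ induces a
homomorphism $V(E)\to V/T_0$. It is surjective and is a section of $\rho$. Hence
$T=T_0$.

Since $\wt{1-x}=1-\wt x$, this section extends to a surjection $A(E)\to A/TA$.
Hence $\rho$ is surjective, with kernel $TA$. The Steinberg relation gives
$\pi\{u\}\in A$ for special $u$, so $\pi TA\subset A$. Finally $A'=A+\pi A$,
because $\pi^2=\pi\eps$, and $\partial_P(a+\pi b)=\rho(b)$ for $a,b\in A$. This
proves (2).
\end{proof}

Applying $\partial_P$ we see that, for $a,b\in V$ and $w\in V\ot V$,
\begin{equation}\label{eq:res}
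\pi\ot a+b\ot\pi+w\in R'\quad\Longrightarrow\quad a-b\in T.
\end{equation}

\begin{lem}\label{lem:gen}
The space $R$ is spanned by $S$ and by the $\lambda(x)$ for which $x,1-x\in U$ and
$x$ is adjacent to $\wt x$.
\end{lem}

\begin{proof}
We first consider an element of $R'$. By subtracting a multiple of $q(\pi)$ and an
element $\pi*a$ we bring it to the form $b\ot\pi+w$ with $w\in V\ot V$. By
(\ref{eq:res}), $b\in T$. Subtracting a combination of the $\lambda(u_N)$ then
leaves an element of $R$.

Apply this with each $Q<P$ in place of $P$. By transfinite induction, $R$ is
spanned by $S$, by the $\lambda(x)$ with $x\in\wn(F)$, and by tensors
$\lambda(x)$ with $x=N/D$, where $N,D,1-x\in U$, $\deg N<2d$ and $\deg D<d$. Such
an $x$ is adjacent to $\wt x$ by (\ref{eq:deg}).
\end{proof}

\subsection{The space $\Omega$}
We let $\Omega$ be the space of those $w\in V\ot V$ for which
$w\ot\pi+V^{\ot3}$ contains an element of $M(F(t))$. Contracting such an element in
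its first factor, and using (\ref{eq:res}), we see that $\Omega\subset V\ot T$. Our
aim is the following statement.

\begin{prop}\label{prop:omega}
$R\cap(V\ot T)\subset\Omega$.
\end{prop}

It follows at once from Lemmas \ref{lem:modS} and \ref{lem:inS} below.

\begin{lem}\label{lem:adj}
If $x,y,1-x,1-y\in U$ and $x$ is adjacent to $y$, then
$\lambda(x)\equiv\lambda(y)$ modulo $S+\Omega$.
\end{lem}

\begin{proof}
Assume $x\neq y$. Both $u=x/y$ and $v=(1-x)/(1-y)$ are special. Consider the
additive tensor
\[
c(x,y)-\{1-y\}\bullet\lambda(u)+\{y\}\bullet\lambda(v).
\]
Modulo $V^{\ot3}$ it equals $w\ot\pi$, where
\[
w=\{u\}\ot\{1-x\}-\{v\}\ot\{y\}-\{1-y\}*\{u\}+\{y\}*\{v\}.
\]
So $w\in\Omega$. By (\ref{eq:w0}), $w\equiv\lambda(x)-\lambda(y)$ modulo $S$.
\end{proof}

\begin{lem}\label{lem:modS}
$R\cap(V\ot T)\subset S+\Omega$.
\end{lem}

\begin{proof}
Let $\mathcal R$ be the image of $R$ in $(V\ot V)/(S+\Omega)$. For $x\in\wn(E)$ let
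$\sigma[x]\in\mathcal R$ be the class of $\lambda(\wt x)$. We claim that $\sigma$
defines a homomorphism $\qpb(E)\to\mathcal R$.

Suppose that $z=N/D$, where $N,D\in U$ are polynomials of degree at most $4d/3$,
and that $1-z\in U$. Write the residue $\bar z$ as the residue of $f/g$, as in
Lemma \ref{lem:small} (1). Then $1-f/g\in U$. Since $4d/3+d/2<2d$, criterion
(\ref{eq:deg}) shows that $f/g$ is adjacent both to $z$ and to $\wt z$. By Lemma
\ref{lem:adj},
\begin{equation}\label{eq:lift}
\lambda(z)=\sigma[\bar z]\quad\text{in }\mathcal R.
\end{equation}

Now let $x\neq y$ in $\wn(E)$, and choose $f,g,h$ as in Lemma \ref{lem:small} (2).
The five arguments of the relation (\ref{eq:five}) for the pair $f/g$, $h/g$ are
\[
\frac fg,\qquad\frac hg,\qquad\frac hf,\qquad
\frac{h(f-g)}{f(h-g)},\qquad\frac{g-f}{g-h}.
\]
For each of these $z$, both $z$ and $1-z$ are, up to sign, monomials in $f,g,h$ and
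their differences. So (\ref{eq:lift}) applies to each. The alternating sum of their
images under $\lambda$ lies in $S$; this is the usual identity, which involves only
the classes of $-1$ and of these six polynomials. Hence $\sigma$ respects
(\ref{eq:five}). Applying (\ref{eq:lift}) to $1/\wt x$ and $1-\wt x$ shows in the
same way that $\sigma$ kills $[x]+[x^{-1}]$ and $[x]+[1-x]$. This proves the claim.

By Lemmas \ref{lem:gen} and \ref{lem:adj}, $\sigma$ is surjective. Since
$\Omega\subset V\ot T$, the map $\rho\ot\rho$ induces a map
$\mathcal R\to R(E)/S(E)$. Its composite with $\sigma$ is $\bar\lambda$, which is
injective by Theorem \ref{thm:bw} for the field $E$. So $\mathcal R\to R(E)/S(E)$
is injective. It kills the image of $R\cap(V\ot T)$, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:sym}
For all $a,b\in T$, the tensors $a*b$ and $q(a)$ lie in $\Omega$.
\end{lem}

\begin{proof}
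If $u$ is special then $q(\{u\})\in\Omega$, by the last tensor of Lemma
\ref{lem:words} (2). Special units span $T$. By (\ref{eq:pol}) it is therefore
enough to prove that $T*T\subset\Omega$. It also follows from (\ref{eq:pol}) that
\begin{equation}\label{eq:tri}
\{x_1/x_0\}*\{x_2/x_0\}\in\Omega
\quad\text{if $x_0,x_1,x_2\in U$ are pairwise adjacent.}
\end{equation}

Let $I$ be the augmentation ideal of the group algebra $k[E^\times]$, whose basis
elements we denote by $\langle x\rangle$. Let $\theta:k[E^\times]\to V$ be the
linear map $\langle x\rangle\mapsto\{\wt x\}$. Then
\begin{equation}\label{eq:theta}
\theta\big((\langle x\rangle-1)(\langle y\rangle-1)\big)=-\{u_{\wt x\wt y}\}.
\end{equation}
Let $T_1$ be spanned by the $\{u_N\}$ with $\deg N\leq d$. By Lemma \ref{lem:mil},
$T=T_1+\theta(I^2)$. There are three products to consider.

\emph{The product $T_1*T_1$.} If $\deg N,\deg N'\leq d$, then $1$, $u_N$ and
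$u_{N'}$ are pairwise adjacent by (\ref{eq:deg}). Now use (\ref{eq:tri}).

\emph{The product $T_1*\theta(I^2)$.} Let $N\in U$ have degree at most $d$ and
residue $x$, and let $y,z\in E^\times$. The three elements
\[
\wt x/\wt y,\qquad N/\wt y,\qquad \wt{zx}/\wt{zy}
\]
are pairwise adjacent by (\ref{eq:deg}). Hence
\[
\{u_N\}*\theta\big((\langle z\rangle-1)(\langle x\rangle-\langle y\rangle)\big)
\in\Omega .
\]
For fixed $x$, the arguments of $\theta$ appearing here span $I^2$.

\emph{The product $\theta(I^2)*\theta(I^2)$.} For $\xi,\eta\in I^2$ let
$B(\xi,\eta)$ be the class of $\theta(\xi)*\theta(\eta)$ modulo $\Omega$. Apply
(\ref{eq:tri}) to $\wt x/\wt y$, $\wt{zx}/\wt{zy}$ and $\wt{z'x}/\wt{z'y}$. By
linearity we get
\[
B(\alpha a,\beta a)=0\qquad
\text{for }\alpha,\beta\in I\text{ and }a=\langle x\rangle-\langle y\rangle .
\]
Take for $a$ in turn $\langle x\rangle-1$, $\langle y\rangle-1$ and their
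difference. By bilinearity we obtain
\[
B(\alpha a,\beta b)=-B(\alpha b,\beta a)\qquad\text{for all }\alpha,\beta,a,b\in I.
\]
For $\gamma\in k[E^\times]$, two applications of this rule give
\[
B(\alpha\cdot\gamma a,\ \beta b)=-B(\alpha b,\ \beta\gamma\cdot a)
=B(\alpha a,\ \beta\gamma\cdot b).
\]
Thus $B(\gamma\xi,\eta)=B(\xi,\gamma\eta)$ for all $\xi,\eta\in I^2$. It follows that
\[
J=\{\xi\in I^2: B(\xi,I^2)=0\}
\]
is an ideal of $k[E^\times]$. If $\wt x$ and $\wt y$ have degree at most $d/2$, the
element (\ref{eq:theta}) lies in $T_1$. By the previous case, $J$ then contains
$(\langle x\rangle-1)(\langle y\rangle-1)$. By Lemma \ref{lem:small} (1) such
elements $x$ generate the group $E^\times$, so these products generate the ideal
$I^2$. Hence $J=I^2$.
\end{proof}

\begin{lem}\label{lem:inS}
$S\cap(V\ot T)\subset\Omega$.
\end{lem}

\begin{proof}
Choose a basis $(e_i)$ of $V$ which contains a basis of $T$, and which contains
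$\eps$ if $\eps\neq0$. Since $q(\eps)=0$, an element $w\in S$ is a combination of the
$q(e_i)$ with $e_i\neq\eps$ and of the $e_i*e_j$ with $i\neq j$. The coefficient of
$q(e_i)$ equals the coefficient of $e_i\ot e_i$ in $w$. If $w\in V\ot T$, it is
therefore zero unless $e_i\in T$. The sum of the remaining terms is a symmetric
tensor in $V\ot T$. It thus lies in $T\ot T$, and involves only those $e_i*e_j$ with
$e_i,e_j\in T$. Now use Lemma \ref{lem:sym}.
\end{proof}

\subsection{The passage from $C(A)$ to $C(A')$}

\begin{prop}\label{prop:step}
$C(A')\subset C(A)+M(F(t))$.
\end{prop}

\begin{proof}
Let $c\in C(A')$, and expand it according to $V'=V\oplus k\pi$. The contraction of
$c$ with a linear form, in either the first or the last factor, lies in $R'$. We
remove the terms involving $\pi$ by subtracting tensors of Lemma \ref{lem:words}
which lie in $V'^{\ot3}$.

Subtracting a multiple of $\pi\ot(\pi+\eps)\ot\pi$, we may assume that
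$\pi\ot\pi\ot\pi$ does not occur. The terms containing $\pi$ twice have the form
\[
a_1\ot\pi\ot\pi+\pi\ot a_2\ot\pi+\pi\ot\pi\ot a_3,\qquad a_i\in V.
\]
Subtracting $a_2\bullet q(\pi)$, we may assume that $a_2=0$. Then $a_1,a_3\in T$ by
(\ref{eq:res}). Since special units span $T$, the first two tensors of Lemma
\ref{lem:words} (2) allow us to remove these terms as well.

Now, modulo $V^{\ot3}$, the tensor $c$ is the sum of three terms, the $i$-th of which
is obtained from some $w_i\in V\ot V$ by inserting $\pi$ in position $i$. Contracting
and using (\ref{eq:res}) we find that
\[
w_1,w_3\in R,\qquad w_1-w_2\in T\ot V,\qquad w_2-w_3\in V\ot T.
\]
Subtracting $\pi\bullet w_1$, we may assume that $w_1=0$, so that $w_2\in T\ot V$. If
$u\neq1$ is special and $a\in V$, then $a\bullet\lambda(u)$ has $w_1=0$ and
$w_2=\{u\}\ot a$. So we may also assume that $w_2=0$. Then $w_3\in R\cap(V\ot T)$, and
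Proposition \ref{prop:omega} allows us to remove the last term. What remains lies in
$C(A')\cap V^{\ot3}=C(A)$.
\end{proof}

\subsection{Every element of $C(F)$ is additive}\label{sub:add}
As $P$ varies, the algebras $A'$ form a well-ordered chain with union $A(F(t))$. Each
$A$ is the union of $A(F)$ and the earlier members of this chain.

\begin{thm}\label{thm:add}
For every infinite admissible field $F$ we have $C(F)=M(F)$.
\end{thm}

\begin{proof}
By Proposition \ref{prop:step} and transfinite induction,
\[
C(F(t))=C(F)+M(F(t)).
\]
The map $s_1-s_0$ kills the first summand. It carries the second into $M(F)$, by Lemma
\ref{lem:spec}. Its image is $C(F)$, by Proposition \ref{prop:diff} with $n=3$.
\end{proof}

\begin{cor}\label{cor:onto}
For every $P$, the maps $R\to R(E)$ and $C(A)\to C(E)$ induced by $\rho$ are surjective.
\end{cor}

\begin{proof}
The injective additive map $x\mapsto\wt x$ induces a map $V^+(E)\to V^+(F(t))$. Its
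composite with $V^+(F(t))\to V(F(t))$ takes values in $V$. This composite therefore
carries $R^+(E)$ into $R$ and $C^+(E)$ into $C(A)$. Following it by $\rho$ gives the
standard map $V^+(E)\to V(E)$. The latter carries $R^+(E)$ onto $R(E)$, and it carries
$C^+(E)$ onto $C(E)$ by Theorem \ref{thm:add} for the field $E$.
\end{proof}

\section{The third homology of $A(F)$}\label{sec:main}

\subsection{A change of rings}
The first paragraph of the following proof is a truncated form of an argument from
Levin's theory of large homomorphisms \cite{Levin}.

\begin{lem}\label{lem:hom}
Let $\rho:A\to\bar A$ be a surjection of graded-commutative quadratic algebras. Let
$A'\supset A$ be a graded algebra such that $A'/A$ is isomorphic, as a right
$A$-module, to $\bar A$ with its generator placed in degree $1$. Let $n\geq4$. Suppose
that $H_2(A)\to H_2(\bar A)$ is surjective, and that $H_3(A)\to H_3(\bar A)$ is
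surjective in all degrees less than $n$.

Then $A'$ is quadratic and $H_3(A)_n\to H_3(A')_n$ is surjective.
\end{lem}

\begin{proof}
Put $W_q=\Tor^A_q(\bar A,k)$. By commutativity, $\bar A$ acts on $W_q$ through $k$. The
change of rings spectral sequence thus reads
\[
E^2_{p,q}=H_p(\bar A)\ot W_q\ \Longrightarrow\ H_{p+q}(A).
\]
It is a spectral sequence of algebras. Indeed, it comes from the double complex
$\bar X\ot_AX$, where $X$ and $\bar X$ are the bar resolutions of $k$ over $A$ and
$\bar A$ with their shuffle products. The edge maps are induced by $\rho$. By
hypothesis, all differentials vanish on $E^2_{2,0}$, and on $E^2_{3,0}$ in degrees less
than $n$. By the Leibniz rule, $d^2$ also vanishes on
$E^2_{2,1}=E^2_{2,0}\cdot E^2_{0,1}$. Hence $W_1$ embeds in $H_1(A)$, and $W_2$ embeds
in $H_2(A)$ in degrees less than $n$. Clearly $W_0=k$.

Call a nonnegative chain complex $Y$ of graded vector spaces \emph{good} if $H_0(Y)$ and
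$H_1(Y)$ are concentrated in degrees $0$ and $1$ respectively, and $H_2(Y)_m=0$ for all
$m<n$ other than $m=2$. We have shown that $N\ot^L_Ak$ is good for $N=\bar A$. It is
also good for $N=k$, since $A$ is quadratic. More generally, $N\ot_A^LY$ is good for
either $N$ whenever $Y$ is a good complex of left $A$-modules. To see this, use the
spectral sequence with terms $\Tor^A_p(N,H_q(Y))$. The modules $H_0(Y)$ and $H_1(Y)$
are trivial, each being concentrated in one degree, and $N\ot_AH_2(Y)$ is a quotient of
$H_2(Y)$.

Filter the bar complex of $A'$, taking for the $j$-th step the span of the tensors with
at most $j$ factors outside $A$. The zeroth step is the bar complex of $A$. Let $L$ be
the bimodule $A'/A$ with its degrees lowered by $1$, so that $L\cong\bar A$ as a right
module. For $j\geq1$ the $j$-th graded piece $G_j$ is the standard complex computing
\[
k\ot^L_A\underbrace{L\ot^L_A\cdots\ot^L_AL}_{j}\ot_A^Lk,
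\]
with both the homological and the internal degree raised by $j$. By the preceding
paragraph the displayed complex is good. So $H_q(G_j)$ is concentrated in degree $q$ for
$q\leq2$. Moreover $H_3(G_j)_n=0$, since $n-j<n$ and $n-j\neq3-j$. Both assertions
follow.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $\ell$ be a prime, and let $F$ be a field which contains a primitive $\ell$-th root
of unity or has characteristic $\ell$. Then
\[
\Tor_3^{K^M_\bullet(F)/\ell}(\mathbb{F}_\ell,\mathbb{F}_\ell)_n=0
\qquad\text{for all }n\neq3.
\]
\end{thm}

\begin{proof}
If $F$ is finite then $A(F)=k\oplus V(F)$, and the statement is clear. For infinite
fields we use induction on $n\geq4$, proving the statement for all admissible fields at
once.

Consider the algebras $A\subset A'$ attached to the polynomials $P$ in section
\ref{sec:filt}. We claim that each of them is quadratic, and that $H_3(A(F))_n$ maps
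onto its third homology in degree $n$. Both properties hold for $A(F)$, and both pass to
increasing unions. So it is enough to pass from $A$ to $A'$.

We apply Lemma \ref{lem:hom} with $\bar A=A(E)$. The condition on $A'/A$ is Lemma
\ref{lem:mil}. The maps $H_2(A)\to H_2(\bar A)$ and $H_3(A)_3\to H_3(\bar A)_3$ are
surjective by Corollary \ref{cor:onto}. For $3<m<n$ we have $H_3(\bar A)_m=0$, by the
inductive hypothesis for the field $E$. This proves the claim.

It follows that $H_3(A(F))_n\to H_3(A(F(t)))_n$ is surjective, so $s_0$ and $s_1$ agree
on the latter group. By Proposition \ref{prop:diff}, $H_3(A(F))_n=0$.
\end{proof}

\begin{cor}
For every admissible field the sequence (\ref{eq:kos}) is exact for all $n\geq1$.
Furthermore $H_q(A(F))_n=0$ whenever $q\neq n$ and $n\leq4$.
\end{cor}

\begin{proof}
The minimal free resolution of $k$ over $A=A(F)$ begins with $A\ot R\to A\ot A_1\to A$.
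The kernel of the first map has $H_3(A)$ as its space of generators. By the theorem it is
generated by its part of degree $3$, which is $C$. The second statement follows from the
theorem and the fact that $A$ is quadratic.
\end{proof}

\subsection{Application to Galois groups}
Suppose that $F$ contains a primitive $\ell$-th root of unity, and let $G$ be its maximal
pro-$\ell$ Galois group. By the norm residue theorem, $H^\bullet(G,k)=A(F)$. Let
$\mathcal C_n$ be the space of continuous functions $G\to k$ which annihilate the
$(n+1)$-st power of the augmentation ideal. The iterated coproduct embeds
$\mathcal C_n/\mathcal C_{n-1}$ in $H_n(A(F))_n\subset V(F)^{\ot n}$. It is conjectured
that this embedding is always an isomorphism; in dual form, the graded group algebra of
$G$ should be the quadratic dual of the Milnor ring (see \cite{MPQT}).

\begin{cor}
The map $\mathcal C_n/\mathcal C_{n-1}\to H_n(A(F))_n$ is an isomorphism for $n\leq5$.
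\end{cor}

\begin{proof}
We use the Eilenberg--Moore spectral sequence of the cochain algebra of $G$ (see
\cite{PosK}). It starts from the groups $H_q(A(F))_m$, placed in total degree $m-q$, and
its limit term at $q=m=n$ is $\mathcal C_n/\mathcal C_{n-1}$. The differentials raise the
total degree by $1$ and lower $q$ by at least $2$. Those leaving $H_n(A(F))_n$ thus take
values in subquotients of $H_q(A(F))_{q+1}$ with $q\leq n-2\leq3$. These groups vanish.
\end{proof}

\begin{exa}
Theorem \ref{thm:main} is a restriction on Galois cohomology which does not follow from
its being quadratic and graded-commutative. Let $A$ be the exterior algebra on
$x_1,\ldots,x_4$ modulo $x_1x_2+x_3x_4$. Its Hilbert series is $1+4s+5s^2$, and the
coefficient of $s^4$ in the reciprocal series is $41$. The quadratic dual of $A$ is the
enveloping algebra of the five-dimensional Heisenberg Lie algebra, so that
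$\dim H_4(A)_4=46$. Taking the Euler characteristic of the bar complex gives
$\dim H_3(A)_4=5$.
\end{exa}

\end{document}
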